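# A decomposition theorem for minimal Kähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** After a quasi-étale cover, a compact Kähler variety with canonical singularities and nef canonical class is a product of non-projective symplectic varieties and of a variety whose algebraic reduction is fibred in torus quotients. Moreover, the algebraic reduction of the original variety is almost holomorphic.

## Introduction

The Mori theory begun in [Pe98] was meant as a tool for finding the structure of non-algebraic Kähler manifolds. Minimal models and abundance have recently been obtained in all dimensions [HX26], [OAI26], [HW26], [HL26]. We determine here how a minimal model can fail to be algebraic.

**Main Theorem.** *Let $X$ be a compact Kähler variety with canonical singularities and with $K_X$ nef.*

1. *There is a finite cover, étale in codimension one,*
$$Y\times S_1\times\dots\times S_k\longrightarrow X$$
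*with the following properties.*

   (a) *The $S_j$ are non-projective irreducible symplectic varieties.*

   (b) *The very general fibre of the algebraic reduction of $Y$ has a finite cover by a torus, again étale in codimension one.*

2. *The algebraic reduction of $X$ is almost holomorphic. If $K_X\equiv 0$, it can be chosen holomorphic.*

*If $X$ is smooth, the cover is étale and the $S_j$ can be taken to be simply connected hyperkähler manifolds.*

We allow $k=0$, and $Y$ may be a point. The torus in (b) may be a point too, and then $Y$ is projective.

The theorem is biregular: $X$ is not replaced by another model, and no divisor is allowed to ramify. Both parts are sharp. A singular $X$ need not split after an étale cover, and there are minimal threefolds without a holomorphic algebraic reduction (sect. 5).

For $K_X\equiv0$, part (1) follows from the decomposition theorem [Be83], [BGL22]. In dimension three, Fujiki [Fu83] described the non-algebraic manifolds up to bimeromorphic equivalence; see [Pe98, 6.3]. Campana [Ca06] proved isotriviality for Kähler families of non-projective hyperkähler manifolds, and in [Ca26] he studies algebraic dimension zero. For hyperkähler manifolds, part (2) was conjectured in [COP10]. The algebraic reduction is related to abundance in [Ji26].

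Here is the plan of the proof. We apply the decomposition theorem to a very general fibre of the Iitaka fibration. Suppose it has a non-projective symplectic factor. By Kodaira's argument, as in [Ca06], the symplectic form then comes from a 2-form on $X$, and this form makes the family of factors locally trivial over a Zariski open set.

The main task is to control what happens outside that set. In sect. 1 we show that a divisor around which the family has monodromy would be a fixed component of all pluricanonical systems. A comparison of Kähler potentials then turns the resulting bimeromorphic product into an actual one. This criterion is related to the splitting theorems for foliations with trivial canonical class on projective varieties in [LPT18], [Dr18], but we assume nothing about the degenerate fibres. Sections 2 and 3 construct the fibration to which it is applied, and sect. 4 treats $Y$.

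We use abundance, which is so far available only in preprints. If $K_X$ is assumed semiample, part (1) depends only on published results. We do not settle the termination of arbitrary sequences of flips, which remains the main open problem of the programme itself.

## A Motivation

In [Pe98] it is explained why minimal models and abundance force simple threefolds to be Kummer. In any dimension, if $X$ is minimal of algebraic dimension zero, abundance gives $K_X\equiv0$ and [BGL22] applies. If $K_X$ is big, $X$ is projective. What is left is the range $0<\kappa(X)<\dim X$.

In this range one does not expect products. A smooth hypersurface of bidegree $(3,4)$ in $\mathbf P_1\times\mathbf P_3$ has nef canonical bundle and is fibred in K3 surfaces. It is simply connected with $b_2=2$, so no K3 surface splits off. The Main Theorem says that this cannot happen with non-algebraic K3 surfaces or their higher-dimensional analogues. For instance:

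*Let $X$ be a compact Kähler manifold with $K_X$ nef. Assume that $X$ is not covered by positive-dimensional images of tori. Then a finite étale cover of $X$ is the product of a projective manifold and of hyperkähler manifolds.*

*Proof.* The torus in (1b) must be a point. So $Y$ is Moishezon and Kähler, hence projective. ∎

## Preliminaries

**(0.1)** A *variety* is a normal irreducible compact complex space. A *fibration* is a surjective holomorphic map with connected fibres. A *quasi-étale cover* is a finite surjective map of varieties which is étale in codimension one. Such a cover is étale over the regular locus, and canonical singularities lift to it.

Finite covers of Kähler varieties are Kähler [Va89]. A connected finite étale cover of a dense Zariski open subset of a variety extends to a finite cover of the variety [DG94].

On a variety with canonical singularities, forms and polyvector fields are understood on the regular locus. Holomorphic forms extend to any resolution [KS21], and so do pluricanonical forms.

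**(0.2)** Let $f:X\dashrightarrow Z$ be a dominant meromorphic map. Its graph associates a subset $f(x)\subset Z$ with each $x\in X$. We call $f$ *almost holomorphic* if the image of its indeterminacy set is not all of $Z$. Then $f$ is proper and holomorphic over a dense Zariski open subset of $Z$. We shall use two facts.

(a) The property is preserved by composition with a generically finite map $Z\dashrightarrow Z'$.

(b) Let $\nu:\tilde X\to X$ be a finite cover. Then $f$ is almost holomorphic if and only if $f\circ\nu$ is. Indeed $\nu$ is open, so $(f\circ\nu)(x)=f(\nu(x))$.

An *algebraic reduction* is a map $f:X\dashrightarrow Z$ to a projective variety inducing an isomorphism of the fields of meromorphic functions. Every meromorphic map from $X$ to a projective variety factors through $f$. The algebraic dimension $a(X)=\dim Z$ is additive on products and is unchanged by finite covers; see [Ue75].

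**(0.3)** Let $g:X\to B$ be a fibration of a Kähler variety. The relative cycle space and the relative Douady space have countably many irreducible components. Each is compact and bimeromorphic to a Kähler manifold [Fu78a], [Fu82], [Li78].

Consequently a very general $b\in B$ lies only under components which dominate $B$. It is also general with respect to any finite list of constructions attached to each component. Very general points will always be chosen in this way.

**(0.4)** We need three results from the Kähler minimal model programme. Let $(X,\Delta)$ be a compact Kähler klt pair with $\Delta$ an effective $\mathbf Q$-divisor.

(a) If $K_X+\Delta$ is nef, it is semiample ([OAI26]; see [HW26, Cor. 1.2] and [HL26]).

(b) $X$ has a small projective modification which is strongly $\mathbf Q$-factorial. In particular every Weil divisor on it is $\mathbf Q$-Cartier [HX26], [HLX26].

(c) If $X$ is strongly $\mathbf Q$-factorial and $K_X+\Delta$ is not nef, then $K_X+\Delta$ is negative on some rational curve [HX26].

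**(0.5)** Consider Kähler varieties with canonical singularities and trivial canonical bundle. Such a variety is *irreducible symplectic* if on each quasi-étale cover the algebra of holomorphic forms is generated by the pull-back of one symplectic form. It is *irreducible Calabi–Yau* if its dimension is at least 3 and each of these algebras is generated by the volume form.

**Theorem** [BGL22]. *A Kähler variety $G$ with canonical singularities and $K_G\equiv0$ has a quasi-étale cover which is a product of a torus, irreducible Calabi–Yau varieties and irreducible symplectic varieties.*

A Kähler variety with canonical singularities which is Moishezon is projective [Na02]. So the Calabi–Yau factors, having no 2-forms, are projective. We write the cover as
$$\nu:T\times P\times S\to G,$$
where $T$ is the torus, $S$ is the product of the non-projective symplectic factors, and $P$ is the product of the remaining factors. We call $\nu$ a *split cover*.

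**(0.6)** Let $S$ be a Kähler variety of dimension $2m$ with canonical singularities and without 1-forms, whose 2-forms are the multiples of a symplectic form $\sigma$. By [BL22], $H^2(S,\mathbf Q)$ is a pure Hodge structure with a non-degenerate rational quadratic form $q$ such that:

- $H^{1,1}$ is the orthogonal complement of $\sigma$ and $\bar\sigma$;
- on $H^{1,1}$, $q(\alpha)$ is a fixed positive multiple of $\int\alpha^2(\sigma\bar\sigma)^{m-1}$;
- $S$ is projective if $q(\alpha)>0$ for some rational $(1,1)$-class $\alpha$.

**0.7 Lemma.** *Let $V\to M$ be a holomorphic map of compact Kähler manifolds which is generically finite onto its image. If all holomorphic 2-forms on $M$ pull back to zero, then $V$ is projective.*

**Proof.** This is Kodaira's argument. A rational class close to a Kähler class of $M$ is represented by $\omega+\tau+\bar\tau$, with $\omega$ Kähler and $\tau$ a holomorphic 2-form. Its pull-back to $V$ is a rational class represented by a semipositive, generically positive $(1,1)$-form. Hence $V$ is Moishezon, and so projective. ∎

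## 1. A splitting criterion

**(1.1)** Let $X$ be a Kähler variety, and let $h:X\dashrightarrow Y_0$ be almost holomorphic with connected fibres of dimension $d>0$. Fix a Kähler resolution $\hat X$ on which $h$ is holomorphic.

There is a smooth dense Zariski open set $Y^\circ\subset Y_0$ with the following properties. The map $h:X^\circ\to Y^\circ$ is proper and flat with normal fibres. Over $Y^\circ$ the map $\hat X\to Y_0$ is a submersion, and its fibres are resolutions of those of $h$. In this section a *fibre* means a fibre over $Y^\circ$.

**1.2 Lemma.** *Assume that the fibres have torsion canonical class. Assume also that some holomorphic $d$-form $\Omega$ on $\hat X$ does not vanish identically on some fibre. Then $X^\circ\to Y^\circ$ is a holomorphic fibre bundle.*

**Proof.** The form $\Omega$ is closed, so $\Omega\wedge\bar\Omega$ has the same integral on all fibres. Thus $\Omega$ is non-zero on each fibre. Since the canonical class is torsion, it has no zeros on the regular locus of the fibre.

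Let $\xi$ be a local vector field on $Y^\circ$. At the regular points of the fibres, $\xi$ has a unique lift $\tilde\xi$ such that $\iota_{\tilde\xi}\Omega$ restricts to zero on the fibres. This lift is holomorphic, and it is defined outside codimension two. So it extends to a vector field on the normal space $X^\circ$, over the domain of $\xi$. As $h$ is proper, the flows [Ka65] of the lifts of coordinate fields give local trivialisations. ∎

**1.3 Theorem.** *In the situation of (1.2), assume in addition that $X$ has canonical singularities, that $K_X$ is semiample, and that the fibre $S$ has no non-zero vector fields or 1-forms. Then there is a quasi-étale cover $Y\times S\to X$ which maps the general slice $\{y\}\times S$ onto a fibre of $h$.*

**Proof.** Being a general fibre, $S$ has canonical singularities. Let $\hat S$ be a resolution and let $\Omega_S$ be the restriction of $\Omega$. Then $\Omega_S^{\otimes m}$ spans $H^0(\hat S,mK_{\hat S})$ for all $m>0$. We may assume $\dim Y_0>0$.

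**(I)** *The monodromy is finite.* The group $\mathrm{Aut}(S)$ is discrete, so the bundle (1.2) is flat. Its monodromy group $\Gamma\subset\mathrm{Aut}(S)$ fixes the restriction of a Kähler class of $X$. Hence $\Gamma$ is finite [Fu78b], [Li78].

Let $\tilde Y^\circ\to Y^\circ$ be the corresponding Galois cover. Extend it to a finite cover of $Y_0$, and let $\hat Y\supset\tilde Y^\circ$ be a resolution. The étale cover $\tilde Y^\circ\times S\to X^\circ$ extends to a Galois cover
$$\pi:\tilde X\to X$$
with group $\Gamma$. The action on $\tilde Y^\circ\times S$ is diagonal, and it is faithful on $S$.

The pull-back of $\Omega$ to $\tilde Y^\circ\times\hat S$ is closed. Its restrictions to the slices $\{y\}\times \hat S$ are therefore cohomologous, hence equal. So $\Omega_S$ is $\Gamma$-invariant.

**(II)** *The projection to $S$ is meromorphic on $\tilde X$.* For $y\in\tilde Y^\circ$, let $Z_y\subset S\times\tilde X$ be the graph of the inclusion $s\mapsto(y,s)$.

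A cycle close to $Z_y$ is finite of degree one over the normal variety $S$. So it is the graph of a map close to that inclusion. Such a map takes values in a single slice, and it induces an automorphism of $S$ close to the identity. This automorphism is the identity.

Thus the $Z_y$ form an open subset of an irreducible component of the cycle space, and this component is compact. Its members sweep out an irreducible analytic subset of $S\times\tilde X$ of dimension $\dim X$. This subset is the closure of the graph of the projection.

We have obtained a bimeromorphic map $(p,q):\tilde X\dashrightarrow\hat Y\times\hat S$.

**(III)** *The cover $\pi$ is quasi-étale.* Suppose that $\pi$ has ramification index $e>1$ along a prime divisor $\tilde D$, and put $D=\pi(\tilde D)$. At a general point of $\tilde D$ the maps $p,q$ are holomorphic, and there are coordinates with
$$\pi(x_1,\dots,x_n)=(x_1^e,x_2,\dots,x_n).$$
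Some $\gamma\in\Gamma$ multiplies $x_1$ by a primitive $e$-th root of unity and fixes the other coordinates.

The image of $\tilde D$ in $S$ is pointwise fixed by $\gamma\ne1$, so it is not all of $S$. Hence $q^*\Omega_S$ restricts to zero on $\tilde D$. This form is also $\gamma$-invariant. Its terms containing $dx_1$ are therefore divisible by $x_1^{e-1}$, and its other terms by $x_1^e$. In other words,
$$q^*\Omega_S\in x_1^e\,\Omega^d(\log\tilde D).$$

Let $\eta_0$ be a local generator of $K_{\hat Y}$. The divisor $D$ does not meet $X^\circ$, so $\tilde D$ does not dominate $\hat Y$. Hence $p^*\eta_0$ restricts to zero on $\tilde D$ as well, and
$$p^*\eta_0\in x_1\,\Omega^{n-d}(\log\tilde D).$$
It follows that the $n$-form $p^*\eta_0\wedge q^*\Omega_S$ vanishes to order at least $e$ along $\tilde D$.

Now let $0\ne\eta\in H^0(X,mK_X)$. As $X$ has canonical singularities, $\eta$ induces a holomorphic pluricanonical form on $\hat Y\times\hat S$. So $\pi^*\eta$ is locally a holomorphic multiple of $(p^*\eta_0\wedge q^*\Omega_S)^{\otimes m}$. Comparing orders along $\tilde D$ gives
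$$m(e-1)+e\cdot\mathrm{ord}_D\,\eta\ \ge\ me .$$
Thus every pluricanonical form vanishes on $D$. This contradicts the semiampleness of $K_X$.

In particular $\tilde X$ has canonical singularities and $K_{\tilde X}$ is semiample.

**(IV)** *Comparison of potentials.* Choose a Kähler manifold $W$ with compatible bimeromorphic morphisms $\mu:W\to\tilde X$ and $r:W\to\hat Y\times\hat S$. The exceptional set of $r$ is a divisor on which all pluricanonical forms of $W$ vanish. Since $K_{\tilde X}$ is semiample, we conclude:
$$\text{every } r\text{-exceptional divisor is } \mu\text{-exceptional.}\tag{$*$}$$

Let $\omega$ be a Kähler form on $\tilde X$, and consider the positive closed current $R=r_*\mu^*\omega$. On $\tilde Y^\circ\times\hat S$ it is the pull-back of $\omega$. Let $\omega_S$ be its restriction to one slice $\{y_0\}\times\hat S$ with $y_0\in \tilde Y^\circ$. This is a smooth semipositive form. Since $b_1(\hat S)=0$, the Künneth formula and the $\partial\bar\partial$-lemma give
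$$R=\theta+\omega_S+dd^c\varphi,$$
with $\theta$ a smooth closed form on $\hat Y$ and $\varphi$ quasi-plurisubharmonic. Put
$$\psi(y)=\sup_{s\in\hat S}\varphi(y,s).$$
Each $\varphi(\cdot,s)$ is $\theta$-plurisubharmonic and $\hat S$ is compact. So $\psi$ is $\theta$-plurisubharmonic, and $\theta+\omega_S+dd^c\psi\ge0$.

By $(*)$, the complement of some set of codimension at least two in $\tilde X$ is an open subset of $\hat Y\times\hat S$. There we have
$$\omega+dd^c(\psi-\varphi)=\theta+\omega_S+dd^c\psi\ge0 .$$
On a normal space, plurisubharmonic functions extend across codimension two. Hence $\psi-\varphi$ is bounded above, so that $\varphi\le\psi\le\varphi+C$. For any fixed $s_0\in\hat S$ we get
$$|\varphi(y,s)-\varphi(y,s_0)|\le C\quad\text{on }\tilde Y^\circ\times\hat S.\tag{$**$}$$

**(V)** *Conclusion.* By (II), the closure in $\tilde X$ of the slice $\tilde Y^\circ\times\{s_0\}$ is analytic. Let $Y$ be its normalisation and $\omega_Y$ the pull-back of $\omega$. After modifying $W$ we have a bimeromorphic morphism $\lambda:W\to Y\times S$.

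On a dense Zariski open subset of $W$, the smooth forms $\mu^*\omega$ and $\lambda^*(\omega_Y+\omega_S)$ differ by $dd^c$ of the function $\varphi(y,s)-\varphi(y,s_0)$. By $(**)$, this function and its negative both extend to quasi-plurisubharmonic functions, and the identity holds on all of $W$. So the two forms are cohomologous.

Let $\kappa$ be a Kähler form on $W$ and let $V\subset W$ be irreducible of dimension $l>0$. Then $\mu(V)$ is a point if and only if $\int_V\mu^*\omega\wedge\kappa^{l-1}=0$, and similarly for $\lambda$. Hence $\mu$ and $\lambda$ have the same fibres. Both targets are normal, so $\tilde X\simeq Y\times S$. ∎

## 2. Varieties with trivial canonical class

We need to know that the factors of a split cover are intrinsic.

**2.1 Lemma.** *Let $G$ be a Kähler variety with canonical singularities and $K_G\equiv0$. There are fibrations $s:G\to G'$ and $u:G\to G''$ with the following property. For every split cover $\nu:T\times P\times S\to G$, the general fibres of $s$ are the images of the general $S$-slices, and the general fibres of $u$ are the images of the general $T$-slices.*

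**Proof.** Take a Galois quasi-étale cover $\hat G\to G$ dominating one or two given split covers. A split cover defines foliations $\mathcal T$ and $\mathcal S$ on $\hat G$, tangent to $T$ and to $S$. We show that they depend only on the variety $\hat G$.

A subgroup of finite index in a product of groups contains a product of subgroups of finite index. Applying this to the fundamental group of the regular locus, we see that $\hat G$ is dominated by a product of quasi-étale covers of the irreducible factors. Contraction with a volume form identifies polyvector fields with forms, so (0.5) gives the following description.

- The vector fields and the 1-forms on $\hat G$ are those coming from $T$.
- The bivector fields annihilated by all 1-forms are the sums $\sum c_j\sigma_j^{-1}$, where $\sigma_j$ runs over the forms of all symplectic factors, projective or not.

Thus $\mathcal T$ is spanned by the global vector fields. The foliations tangent to the individual symplectic factors are the minimal non-zero images of the bivector fields just described. Finally, $\mathcal S$ is the sum of those among them whose general leaf closure is not Moishezon. This proves the claim.

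Let $\hat G\to\hat G'$ be the Stein factorisation of $\hat G\to T\times P$. Its general fibres are the leaf closures of $\mathcal S$, so the Galois group permutes them. The map is equidimensional onto a normal variety, hence open. Therefore the Galois group permutes all fibres and acts on $\hat G'$. Passing to the quotients gives $s$. The map $\hat G\to P\times S$ gives $u$ in the same way. ∎

**2.2 Remark.** A general $S$-slice meets $\nu^{-1}(\mathrm{Sing}\,G)$ in codimension at least two. It is therefore a quasi-étale cover of the corresponding fibre $S_0$ of $s$. In particular $S_0$ has no vector fields and no 1-forms.

**2.3 Lemma.** *A non-projective irreducible symplectic variety $S$ has a holomorphic algebraic reduction.*

**Proof.** The lattice argument is the one used for manifolds in [COP10]. Assume $a(S)>0$ and take $S'\to S$ as in (0.4b). An algebraic reduction of $S'$ is given by a linear system without fixed components. Let $M$ be a member.

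The class $M^2$ is represented by an effective cycle, so $q(M)\ge0$ by (0.6). As $S'$ is not projective, $q$ is negative semidefinite on the rational $(1,1)$-classes. Hence $q(M)=0$, and $M$ is orthogonal to all these classes. Intersection with a curve $C$ is given by $q(c,\cdot)$ for some rational $(1,1)$-class $c$. So $M\cdot C=0$ for every curve $C\subset S'$.

Apply (0.4c) and (0.4a) to the klt pair $(S',\varepsilon M)$. We find that $M$ is semiample, and its Iitaka fibration is an algebraic reduction. It contracts all curves. In particular it contracts the fibres of the projective map $S'\to S$, so it descends to $S$. ∎

**2.4 Corollary.** *Every $G$ as in (2.1) has a holomorphic algebraic reduction.*

**Proof.** This holds for tori and for projective varieties, hence by (2.3) for a split cover. So a Galois cover $\hat G$ dominating it carries a semiample line bundle $L$ with $\kappa(L)=a(G)$. A power of the product of the Galois conjugates of $L$ descends to a semiample line bundle on $G$ with the same Iitaka dimension. ∎

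## 3. Splitting off the symplectic factors

**(3.1)** Let $X$ be a Kähler variety with canonical singularities and $K_X$ semiample. Let $g:X\to B$ be its Iitaka fibration. The base $B$ is projective, and the general fibre $G_b$ has canonical singularities and torsion canonical class.

**3.2 Proposition.** *Let $b\in B$ be very general. Suppose that a split cover $T\times P\times S$ of $G_b$ has $d=\dim S>0$. Then $X$ has a quasi-étale cover of the form $Y\times S$.*

**Proof.** **(1)** *We spread out the fibration $s$ of (2.1), at first after a base change.*

Let $S_0$ be a general fibre of $s:G_b\to G_b'$. A cycle of $G_b$ close to $S_0$ is again a fibre of $s$. So the general fibres of $s$ are dense in an irreducible component $\Sigma$ of the cycle space of $G_b$.

Take a component of the relative cycle space of $g$ containing $\Sigma$. Let $\mathcal C$ be its normalisation and $\mathcal U\to\mathcal C$ the universal cycle. By (0.3), $\mathcal C$ dominates $B$. Let $\mathcal C\to B'\to B$ be the Stein factorisation. By the choice of $b$:

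- $B'\to B$ is étale over $b$;
- the fibres of $\mathcal C\to B'$ over the points above $b$ are irreducible, of the general dimension;
- they map birationally onto pairwise distinct families of cycles.

One of these fibres, say $\mathcal C_{b'}$, maps onto $\Sigma$. In particular $\dim\mathcal U=\dim X$.

Let $X'$ be the normalisation of the main component of $X\times_BB'$. Over $b'$ the evaluation map $\mathcal U\to X'$ is generically one-to-one. Since $b'$ is general, $\mathcal U\to X'$ is bimeromorphic.

Every member of $\Sigma$ lies in one fibre of $s$, so a member meeting $S_0$ is supported on $S_0$. Hence $\mathcal U\to X'$ has finite fibres over $S_0$, and it is an isomorphism there by Zariski's main theorem. We obtain an almost holomorphic map
$$h':X'\dashrightarrow\mathcal C$$
having $S_0$ as a fibre.

Take $\hat X'$ and $\mathcal C^\circ$ as in (1.1), with $\mathcal C^\circ$ lying over the étale locus of $B'\to B$. These data depend only on $\mathcal C$. So we may assume that $\mathcal C^\circ$ meets $\mathcal C_{b''}$ for every $b''$ over $b$, and that $[S_0]\in\mathcal C^\circ$. The fibres over $\mathcal C^\circ$ lie in fibres of $g$, so their canonical class is torsion by adjunction.

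**(2)** *The family is locally trivial.*

Write $S=\prod S_j$, with symplectic forms $\sigma_j$. A holomorphic 2-form on $\hat X'$ pulls back, via $S\to S_0$, to a form $\sum c_j\sigma_j$. Apply (0.7) to a resolution of a general $S_j$-slice. Since $S_j$ is not Moishezon, there is a 2-form with $c_j\ne0$.

A general 2-form $\sigma$ on $\hat X'$ therefore has all $c_j\neq0$. Then $\Omega=\sigma^{d/2}$ does not vanish on $S_0$. By (1.2), all fibres of $h'$ over $\mathcal C^\circ$ are isomorphic to $S_0$, and $\Omega$ is non-zero on each of them.

**(3)** *The base change is trivial.*

Let $b''\in B'$ be any point over $b$. Then $h'$ restricts to an almost holomorphic map $G_b\dashrightarrow\mathcal C_{b''}$. By (2) and (2.2), this map satisfies the assumptions of (1.3). So there is a quasi-étale cover $G_1\times S_0\to G_b$ whose general $S_0$-slices map onto the general members of $\mathcal C_{b''}$.

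Combine a split cover of $G_1$ with $S\to S_0$. This gives a split cover of $G_b$ whose non-projective symplectic part contains $S$ as a factor. By (2.1), the general members of $\mathcal C_{b''}$ lie in fibres of $s$. Having dimension $d$, they are fibres of $s$. Thus $\mathcal C_{b''}$ maps onto $\Sigma$, and $b''=b'$.

Hence $B'=B$ and $X'=X$. Now (1.3), applied to $h'$, gives a quasi-étale cover $Y\times S_0\to X$. Composing with $S\to S_0$ finishes the proof. ∎

The factor $Y$ is again Kähler, with canonical singularities and semiample canonical class. Induction on the dimension gives:

**3.3 Corollary.** *$X$ has a quasi-étale cover $Y\times S_1\times\dots\times S_k$, with the $S_j$ non-projective and irreducible symplectic, such that the very general fibre of the Iitaka fibration of $Y$ has a split cover of the form $T\times P$.*

## 4. The algebraic reduction

**4.1 Theorem.** *Let $Y$ be as in (3.3). Then its algebraic reduction $f:Y\dashrightarrow Z$ is almost holomorphic, and the very general fibre of $f$ has a quasi-étale cover by a torus.*

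**Proof.** Let $g:Y\to B$ be the Iitaka fibration. It factors through $f$, and we choose $Z$ so that $Z\to B$ is holomorphic. Fix a very general $b\in B$. Write $G=G_b$, let $f_b:G\dashrightarrow Z_b$ be the restriction of $f$, and let $\nu:T\times P\to G$ be a split cover.

**(1)** *The map $u:G\to G''$ of (2.1) factors through $f_b$.*

We may assume $\dim P>0$. The variety $G''$ is a finite quotient of a finite cover of $P$, so it is projective. Let $L$ be the pull-back under $u$ of a very ample line bundle.

A small deformation of a member of $|L|$ is a member of $|L\otimes\xi|$, with $\xi\in\mathrm{Pic}^0(G)$ close to $0$. Now $\nu^*L$ is trivial on the $T$-slices, and $\mathrm{Pic}^0(T\times P)=\mathrm{Pic}^0(T)$. The existence of a section thus forces $\nu^*\xi=0$. So $\xi$ is killed by $\deg\nu$, and being close to $0$ it is trivial. Therefore $|L|$ is an irreducible component of the Douady space of $G$.

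Take a component of the relative Douady space containing $|L|$. Let $\mathcal D$ be a Kähler resolution of it, with Stein factorisation $\mathcal D\to B'\to B$. By (0.3), some smooth fibre $\mathcal D_{b'}$ is birational to $|L|$. So no smooth fibre of $\mathcal D\to B'$ has holomorphic 1-forms or 2-forms. Over the smooth locus, every holomorphic 2-form on $\mathcal D$ is then a pull-back from $B'$.

By (0.7), the main component of the preimage of a general curve in $B'$ is Moishezon. As $B'$ is projective, two general points of $\mathcal D$ lie on a connected curve. Hence $\mathcal D$ is projective, by Campana's criterion [Ca81].

Associate with a general $x\in Y$ the cycle of those points of $\mathcal D$ whose divisor contains $x$. This defines a meromorphic map from $Y$ to a Chow variety of $\mathcal D$, which must factor through $f$. For general $x\in G$, the part of the cycle lying in $\mathcal D_{b'}$ determines the hyperplane of members of $|L|$ through $x$. So it determines $u(x)$. This proves (1).

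**(2)** *$f_b$ has maximal rank among the maps defined by multiples of one divisor.*

Let $M$ be a Weil divisor on $Y$ such that $f$ is given by sections of $\mathcal O_Y(M)$. For $m>0$ the map $Y\dashrightarrow\mathbf P(g_*\mathcal O_Y(mM))$ has a projective target, so it factors through $f$. As $b$ is very general, its restriction to $G$ is the map defined by $|mM_G|$. The section ring of $\nu^*M_G$ is integral over that of $M_G$. Hence
$$\dim Z_b=\kappa(G,M_G)=\kappa(T\times P,\nu^*M_G).$$

**(3)** *Conclusion.*

A resolution of $P$ has no 1-forms. By the seesaw principle, $\nu^*M_G$ is therefore linearly equivalent to the sum of the pull-backs of effective divisors $M_T$ on $T$ and $M_P$ on $P$. The divisor $M_T$ is the pull-back of an ample divisor on an abelian variety $A=T/T'$, where $T'$ is a subtorus. So $f_b\circ\nu$ factors as
$$T\times P\longrightarrow A\times P\dashrightarrow Z_b .$$

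By (1), the components of the general fibres of $f_b\circ\nu$ lie in $T$-slices. Hence $|M_P|$ defines a generically finite map. Then (2) gives $\dim Z_b=\dim A+\dim P$, so $A\times P\dashrightarrow Z_b$ is generically finite.

By (0.2), $f_b$ is almost holomorphic. Its graph is the fibre over $b$ of the graph of $f$, so $f$ is almost holomorphic too.

Choose $Z^\circ\subset Z$ as in (1.1), and smooth over $B$. The general fibre of $f_b$ is the image of a translate of $T'$ in a $T$-slice. By passing to the limit, the same holds for every fibre $F$ over $Z^\circ\cap Z_b$. The variety $G$ is smooth at the regular points of $F$, so $\nu$ is étale over them. Hence $T'\to F$ is quasi-étale. ∎

**(4.2) Proof of the Main Theorem.** By (0.4a), $K_X$ is semiample. Part (1) is then (3.3) together with (4.1).

The algebraic reduction of $Y\times\prod S_j$ is the product of those of the factors. It is almost holomorphic by (4.1) and (2.3). Its base is generically finite over the base of the algebraic reduction of $X$. So the first assertion of (2) follows from (0.2). The second is (2.4).

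If $X$ is smooth, the cover is étale and all factors are smooth. By [Be83] and the definition in (0.5), each $S_j$ has a finite étale cover which is a simply connected hyperkähler manifold. ∎

## 5. Examples

**5.1 Example.** *A minimal Kähler threefold without a holomorphic algebraic reduction.*

Let $S$ be a K3 surface whose Picard group is generated by a non-zero class of square $0$. Then $a(S)=1$, and $S$ has an elliptic fibration over $\mathbf P_1$ whose singular fibres are nodal or cuspidal rational curves. Put
$$X=S\times_{\mathbf P_1}S,$$
with projection $g:X\to\mathbf P_1$. This is a Kähler threefold with isolated compound Du Val singularities, so it is terminal. By adjunction $K_X=g^*\mathcal O(2)$ is nef.

The difference map sends $X$ meromorphically onto the Jacobian surface of $S$, which is projective. Since $X$ dominates $S$, we have $a(X)=2$, and the difference map is an algebraic reduction.

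Suppose $\varphi:X\to Z$ were a holomorphic algebraic reduction. It would contract the translates of the diagonal in the smooth fibres of $g$. By continuity it would contract the diagonal of a singular fibre $N\times N$. On the normalisation $\mathbf P_1\times\mathbf P_1$ the diagonal is ample, so $\varphi$ would contract all of $N\times N$. By rigidity it would contract the nearby fibres of $g$. This contradicts $\dim Z=2$.

**5.2 Example.** *An étale cover does not suffice in (1).*

Let $C$ be a hyperelliptic curve of genus at least 2. Let $S$ be the Kummer surface of a two-dimensional torus of algebraic dimension zero. Translation by a point of order two induces a symplectic involution of $S$. Let $X$ be the quotient of $C\times S$ by the product of this involution with the hyperelliptic one.

Then $X$ has isolated singularities of type $\frac12(1,1,1)$, and $K_X$ is nef. It is simply connected, since its map to $\mathbf P_1$ has simply connected fibres and a section. Having isolated singularities, it is not a non-trivial product. The general fibre of its algebraic reduction is $S$, so $X$ cannot itself be the factor $Y$.

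**5.3 Example.** *Part (2) needs the assumption on $K_X$.*

Let $T$ be a positive-dimensional torus with $a(T)=0$, and let $L\in\mathrm{Pic}^0(T)$ be non-torsion. Put $X=\mathbf P(\mathcal O\oplus\mathcal O\oplus L)$. The two trivial summands define a pencil whose base locus is a section of $X\to T$. The members of the pencil are isomorphic to $\mathbf P(\mathcal O\oplus L)$.

These members have algebraic dimension zero, because the trivial bundle is the only line bundle on $T$ with a section. So the pencil is the algebraic reduction of $X$, and it is not almost holomorphic.
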